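\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Hyp}{\mathcal{H}^{hyp}(g-1,g-1)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\title{Algebraically Primitive Teichm\"uller Curves of Hyperelliptic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We classify the algebraically primitive Teichm\"uller curves in the hyperelliptic component $\Hyp$ in every genus. Such a curve exists if and only if $2g+1$ is prime, and in that case the regular $(4g+2)$-gon generates the only one. This was previously known for $g=2,3$. Furthermore, we show that an algebraically primitive Veech surface on a hyperelliptic Riemann surface must lie in a hyperelliptic component if it has a zero of order at least three. Both results are proved by pinching cylinders and comparing the divergent part of the derivative of the period matrix with the orders of vanishing of the eigenforms.
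\end{abstract}

\section{Introduction}

In \cite{Ve1,Ve2}, Veech discovered that the surfaces glued from regular polygons generate closed Teichm\"uller discs, now called Teichm\"uller curves. The trace field of a Teichm\"uller curve in genus $g$ has degree at most $g$, and the curve is \emph{algebraically primitive} if the degree equals $g$. For example, the regular $(4g+2)$-gon with opposite sides identified lies in $\Hyp$ and has trace field $\Q(\cos\frac{\pi}{2g+1})$. It is algebraically primitive exactly when $2g+1$ is prime.

McMullen \cite{Mc} proved that the regular decagon generates the only algebraically primitive Teichm\"uller curve in $\mathcal{H}(1,1)$. M\"oller \cite{Mo3} then showed that $\Hyp$ contains only finitely many for each $g$. Further finiteness theorems were obtained in \cite{BM,MW,BHM}, and Eskin, Filip and Wright \cite{EFW} proved finiteness in every genus $g\geq 3$. These theorems do not identify the curves. Winsor \cite{Wi} proved that the regular $14$-gon gives the only example in $\mathcal{H}^{hyp}(2,2)$, and the component $\mathcal{H}^{hyp}(2g-2)$ is the subject of a recent preprint of Lee \cite{Lee}. To our knowledge, the classification in $\Hyp$ has remained open for every $g\geq4$. We carry it out here.

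\begin{theorem}\label{MainComp}
Let $g\geq 3$. If $2g+1$ is composite, then there are no algebraically primitive Teichm\"uller curves in $\Hyp$. If $2g+1$ is prime, then the regular $(4g+2)$-gon generates the only one.
\end{theorem}

Hyperelliptic surfaces also occur in many other strata, where they form loci of positive codimension. Our second result excludes most of these loci.

\begin{theorem}\label{MainLoci}
Let $(X,\omega)$ be an algebraically primitive Veech surface such that $X$ is hyperelliptic and $(X,\omega)$ does not lie in a hyperelliptic component. Then every zero of $\omega$ has order at most two. Furthermore, if the trace field has no subfields other than $\Q$ and itself, e.g. if $g$ is prime, then either all zeros are simple, or all zeros are double and lie at Weierstrass points.
\end{theorem}

Thus an algebraically primitive hyperelliptic Veech surface with more than one zero, one of which has order at least three, is an affine image of a regular polygon. We do not settle the loci left by Theorem \ref{MainLoci}, and we make no claim about trace fields of degree less than $g$.

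Our method has a parallel in the work of Aulicino \cite{Au} on Teichm\"uller discs along which the derivative of the period matrix has rank one. He pinched the cylinders in a periodic direction and used the divergent part of the derivative, which is a sum of products of residues (cf. \cite[Section 4]{Fo}), to determine the connectivity graph of the limit. In our setting the derivative is diagonal instead of rank one. The resulting orthogonality of residues is known from \cite{BM}. We combine it with the Harder--Narasimhan filtration of the Hodge bundle, which was computed for hyperelliptic loci by Yu and Zuo \cite{YZ} and was used to locate zeros of eigenforms in \cite{BHM}. The use of torsion to place the nodes at roots of unity is due to McMullen and M\"oller \cite{Mc,Mo3}. Lee \cite{Lee} treats the Galois conjugates of the data at a cusp as orthogonal vectors related by polynomials, and shows that these are Chebyshev polynomials. This suggested Lemma \ref{TwoConditions} below, though we use none of the results of \cite{Lee}.

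We first establish the orthogonality and the filtration, cf. Lemmas \ref{Orth} and \ref{Filt}. Together they restrict the ways in which two nodes can disconnect a degenerate surface, cf. Lemma \ref{Balanced}, and Theorem \ref{MainLoci} follows. Next we determine the irreducible degenerate surfaces of an algebraically primitive curve in $\Hyp$, cf. Proposition \ref{Roots}. Finally, a first variation of the periods shows that at most one such curve passes through this degenerate surface, cf. Lemma \ref{Submersion}. No step requires a computer.

\section{Preliminaries}

\subsection{Teichm\"uller Curves and Their Cusps}

Let $(X,\omega)$ be a Veech surface of genus $g\geq2$. Choose a torsion-free subgroup of finite index in its affine group that fixes every zero and acts trivially on $H_1(X,\Z/3\Z)$. The quotient of the Teichm\"uller disc by this subgroup is a curve $B$. It carries a family of Riemann surfaces, which extends to a family of stable curves $f:\mathcal{X}\to\overline B$. Let $\mathcal{K}$ be the relative dualizing sheaf and let $E=f_*\mathcal{K}$ be the Hodge bundle. The differentials generating the disc span a line subbundle $L\subset E$ of positive degree. We recall the following standard facts \cite{Ve1,Ma,Mo1,CM}.

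The direction of any saddle connection is periodic and determines a cusp, and every cusp arises in this way. The fiber $X_0$ over the cusp is obtained by pinching the core curves $\alpha_e$ of the cylinders. Its irreducible components, called \emph{parts}, correspond to the connected components of the union of the saddle connections in that direction. The monodromy around the cusp is the product of the $\mu_e$-th powers of the Dehn twists about the $\alpha_e$, for some positive integers $\mu_e$.

A generator of $L$ at the cusp has a simple pole at every node, and its zeros are those of $\omega$, with the same orders. In particular, every part contains a zero. The zeros $P$, of orders $m_P$, define disjoint sections of $f$ that miss the nodes, and $\mathcal{K}\cong f^*L\otimes\mathcal{O}(\sum m_PP)$. Restricting to $P$ shows that the conormal bundle $N_P=P^*\mathcal{K}$ satisfies
\begin{equation}\label{SelfInt}
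\deg N_P=-P^2=\frac{\deg L}{m_P+1}>0.
\end{equation}

\subsection{Real Multiplication and Torsion}

From now on $(X,\omega)$ is algebraically primitive, with trace field $K\subset\R$. Let $\Sigma$ be the set of the $g$ embeddings of $K$. The group $\mathrm{Gal}(\overline\Q/\Q)$ acts transitively on $\Sigma$.

\begin{theorem}[M\"oller \cite{Mo1}]\label{Split}
The field $K$ is totally real and the plane $\mathbb{L}_{id}\subset H^1(X,\R)$ spanned by $\Re\omega$ and $\Im\omega$ is defined over $K$. Its Galois conjugates $\mathbb{L}_\sigma$ give a decomposition $H^1(X,\R)=\bigoplus_{\sigma\in\Sigma}\mathbb{L}_\sigma$ into sub-variations of Hodge structure over $B$, which is orthogonal for the intersection form. Accordingly, $E=\bigoplus_{\sigma\in\Sigma}L_\sigma$ is a sum of line bundles on $\overline B$, with $L_{id}=L$.
\end{theorem}

The elements of $L_\sigma$ are called \emph{eigenforms}.

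\begin{theorem}[M\"oller \cite{Mo2}]\label{Torsion}
For any two zeros $P$ and $Q$, there is an integer $N\geq1$ such that $N(P-Q)$ is a principal divisor on every smooth fiber of $f$.
\end{theorem}

\subsection{Hyperelliptic Veech Surfaces}

We also assume throughout that $X$ is hyperelliptic. The hyperelliptic involution $\iota$ is affine with derivative $-\mathrm{Id}$. Hence it acts on the family $\mathcal{X}$, and it acts by $-1$ on every fiber of $E$. Let $P_1,\ldots,P_s$ represent the orbits of $\iota$ on the zeros, and let $m_j$ be the order of $P_j$. By \cite{KZ}, the surface lies in a hyperelliptic component if and only if $s=1$.

\begin{definition}
The set of \emph{exponents} of $P_j$ is
$$\Lambda_j=\Big\{\frac{k}{m_j+1}\ \Big|\ 1\leq k\leq m_j,\ \text{with $k$ odd if $\iota P_j=P_j$}\Big\}.$$
\end{definition}

A zero fixed by $\iota$ has even order, so $\sum_j|\Lambda_j|=g-1$.

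\section{The Derivative of the Period Matrix and the Zeros of Eigenforms}

The two lemmas of this section describe the eigenforms at a cusp, first by their poles and then by their zeros.

\subsection{The Derivative of the Period Matrix at a Cusp}

Fix a cusp and orient the curves $\alpha_e$. The \emph{connectivity graph} of $X_0$ has a vertex for each part and an edge $e$ for each node. Let $W$ be its cycle space over $\Q$, i.e. the space of rational vectors $(\rho_e)$ that satisfy the residue theorem on every part. We have $\dim W\leq g$, with equality if and only if every part is rational. In that case $\theta\mapsto(\int_{\alpha_e}\theta)_e$ identifies the stable forms on $X_0$ with $W\otimes\C$.

Let $q$ be a coordinate at the cusp. By the Picard--Lefschetz formula, the derivative $d\Pi/dq$ of the period matrix has a simple pole at $q=0$, and its residue is a constant multiple of the bilinear form
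$$\langle\rho,\rho'\rangle=\sum_e\mu_e\rho_e\rho'_e .$$
Theorem \ref{Split} makes $d\Pi/dq$ diagonal in a basis of eigenforms. The next lemma records what this means in the limit.

The image of $\mathbb{L}_{id}$ under $u\mapsto(u(\alpha_e))_e$ is the line spanned by the signed circumferences of the cylinders. Since $\mathbb{L}_{id}$ is defined over $K$, this line is spanned by a vector $c$ whose entries are nonzero elements of $K$. The image of $\mathbb{L}_\sigma$ is then spanned by $c^\sigma=(\sigma(c_e))_e$.

\begin{lemma}\label{Orth}
Every part of $X_0$ is rational, the vectors $c^\sigma$ form an orthogonal basis of $W\otimes\R$ for $\langle\cdot,\cdot\rangle$, and the fiber of $L_\sigma$ at the cusp is spanned by $c^\sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal{T}$ be the monodromy around the cusp. For $u,v\in H^1(X,\R)$, the intersection number of $\mathcal{T}u-u$ with $v$ is $\pm\sum_e\mu_eu(\alpha_e)v(\alpha_e)$. Since $\mathcal{T}$ preserves the orthogonal decomposition of Theorem \ref{Split}, we get $\langle c^\sigma,c^\tau\rangle=0$ for $\sigma\neq\tau$. The form is positive definite, so the $g$ vectors $c^\sigma$ are independent and $\dim W=g$. The periods over the $\alpha_e$ of a local generator of $L_\sigma$ are proportional to $c^\sigma$ for $q\neq0$, and they are continuous at $q=0$.
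\end{proof}

\subsection{Orders of Vanishing}

Let $\mathcal{J}_j=f_*\big(\mathcal{K}/\mathcal{K}(-m_jP_j)\big)$ if $\iota P_j\neq P_j$. If $\iota P_j=P_j$, let $\mathcal{J}_j$ be the $(-1)$-eigenbundle of $\iota$ on this bundle of jets. Filter $\mathcal{J}_j$ by order of vanishing. The coefficient of $z^{k-1}dz$ gives a graded piece $N_{P_j}^k$, so by (\ref{SelfInt}) the graded pieces have degrees $\lambda\deg L$, for $\lambda\in\Lambda_j$.

For $0\leq\lambda<1$, let $E^{>\lambda}\subset E$ consist of the forms whose coefficient of $z^{k-1}dz$ at $P_j$ vanishes for all $j,k$ with $k/(m_j+1)\leq\lambda$. Let $\lambda_\sigma=\deg L_\sigma/\deg L$. The following lemma is essentially contained in \cite{YZ,BHM}. We give the proof because we need it at the cusps.

\begin{lemma}\label{Filt}
Taking jets gives an isomorphism $E/L\cong\bigoplus_j\mathcal{J}_j$ over $\overline B$. Furthermore, $E^{>\lambda}=\bigoplus_{\lambda_\sigma>\lambda}L_\sigma$ for $0\leq\lambda<1$.
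\end{lemma}

\begin{proof}
Let $\theta$ be a stable form on any fiber whose image in every $\mathcal{J}_j$ is zero. Since $\iota^*\theta=-\theta$, it vanishes at every zero of $\omega$ at least to the order of $\omega$. The form $\omega$ generates the dualizing sheaf everywhere else, so $\theta/\omega$ is a regular function on a connected projective curve, hence constant. Thus the kernel is $L$ on every fiber, and the first claim follows because both sides have rank $g-1$.

Consequently, the $E^{>\lambda}$ are subbundles. The smallest is $L$, and the successive quotients are direct sums of line bundles of equal degree $\lambda\deg L$, with $\lambda<1$ strictly decreasing. This is therefore the Harder--Narasimhan filtration of $E$. The Harder--Narasimhan filtration of $\bigoplus L_\sigma$ is also given by ordering the summands by degree, and the second claim follows from its uniqueness.
\end{proof}

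\section{The Connectivity Graph in a Hyperelliptic Locus}

The goal of this section is to prove Theorem \ref{MainLoci}. We assume throughout that $s\geq2$. We will show that the zeros must be separated at the cusps in many ways, and that Lemmas \ref{Orth} and \ref{Filt} allow too few.

Let $X_0$ be the fiber over a cusp. Since $\iota^*\omega=-\omega$ and $\omega$ has a pole at every node, $\iota$ exchanges the two branches of any node that it fixes. The quotient $X_0/\iota$ has arithmetic genus zero because there are no invariant stable forms. It is therefore a tree of spheres, and each of its nodes is the image of two nodes of $X_0$ exchanged by $\iota$.

\begin{definition}
A \emph{cut} is a node of $X_0/\iota$ at some cusp. It divides $X_0$ into two $\iota$-invariant subcurves $X'$ and $X''$. We denote the cut by the set $S=\{j\mid P_j\in X'\}$.
\end{definition}

Both $S$ and its complement are nonempty because every part contains a zero.

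\begin{lemma}\label{Separate}
If $a\in\Q^s$ is nonzero and $\sum_ja_j=0$, then there is a cut $S$ such that $\sum_{j\in S}a_j\neq0$. In particular, a cut exists.
\end{lemma}

\begin{proof}
By contradiction, assume that there is no such cut. We may take $a$ to be integral. Let $D=\sum_ja_j(P_j+\iota P_j)$. On the generic fiber $D$ is pulled back from a divisor of degree zero on $\mathbb{P}^1$, so $D$ is linearly equivalent to a divisor $V$ supported on fibers.

The complement of a sphere in the tree $X_0/\iota$ is a union of sides of cuts. Hence the $a_j$ sum to zero on each sphere, and $D$ has degree zero on every part of every fiber. This gives $D^2=D\cdot V=0$. On the other hand, the zeros are disjoint sections, so $D^2<0$ by (\ref{SelfInt}).
\end{proof}

Fix a cut $S$. Let $U'$ be the space of stable forms vanishing identically on $X''$, and $U''$ the space of those vanishing identically on $X'$. They are the cycle spaces of two subgraphs, so they are subspaces of $W\otimes\C$ defined over $\Q$. Their direct sum is the hyperplane of forms with no residue at the two nodes of the cut. This hyperplane contains none of the $c^\sigma$. In particular it is complementary to $L$, and Lemma \ref{Filt} gives isomorphisms
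\begin{equation}\label{Sides}
U'\cong\bigoplus_{j\in S}\mathcal{J}_j,\qquad U''\cong\bigoplus_{j\notin S}\mathcal{J}_j
\end{equation}
on the fibers at the cusp.

For $A\subset\Sigma$, let $\mathrm{pr}_A(\rho)=(\langle\rho,c^\sigma\rangle)_{\sigma\in A}\in\C^A$. Let $r'(A)$ and $r''(A)$ be the ranks of $\mathrm{pr}_A$ on $U'$ and on $U''$. Call $A$ \emph{tight} if $A\neq\Sigma$ and $r'(A)+r''(A)=|A|$. Finally, let $A_\lambda=\{\sigma\mid\lambda_\sigma\leq\lambda\}$.

\begin{lemma}\label{Tight}
\begin{itemize}
\item[(1)] For $0\leq\lambda<1$, the set $A_\lambda$ is tight and $r'(A_\lambda)=\sum_{j\in S}|\Lambda_j\cap[0,\lambda]|$.
\item[(2)] The functions $r'$ and $r''$ are Galois invariant, and no set with one element is tight.
\item[(3)] If $A$ and $A'$ are tight and $A\cup A'\neq\Sigma$, then $A\cap A'$ and $A\cup A'$ are tight. If moreover $A\cap A'=\emptyset$, then $r'(A\cup A')=r'(A)+r'(A')$.
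\end{itemize}
\end{lemma}

\begin{proof}
By Lemmas \ref{Orth} and \ref{Filt}, the kernel of $\mathrm{pr}_{A_\lambda}$ is $E^{>\lambda}$. Thus (1) follows from (\ref{Sides}).

For rational $\rho$ we have $\langle\rho,c^\sigma\rangle=\sigma(\langle\rho,c\rangle)$. This gives the Galois invariance. It also shows that if $\rho\neq0$, then none of these numbers vanishes, because they do not all vanish. Hence $r'(\{\sigma\})=r''(\{\sigma\})=1$, which proves (2).

Let $\delta(A)=r'(A)+r''(A)-|A|$. If $A\neq\Sigma$, then the kernel of $\mathrm{pr}_A$ contains some $c^\sigma$, so $\mathrm{pr}_A$ maps the hyperplane $U'\oplus U''$ onto $\C^A$. Therefore $\delta(A)\geq0$. Rank functions are submodular, so
$$\delta(A\cap A')+\delta(A\cup A')\leq\delta(A)+\delta(A').$$
In the situation of (3) the right side is zero, and both terms on the left must vanish. Equality then holds in the submodular inequality for $r'$, which is the last claim.
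\end{proof}

We next pass to minimal tight sets. This device is familiar from proofs of Kneser's theorem for field extensions, cf. \cite{BSZ}.

\begin{lemma}\label{Blocks}
Let $Z$ be a minimal nonempty tight set. If $|Z|\leq g/2$, then the Galois translates of $Z$ partition $\Sigma$. If $|Z|>g/2$, then their complements partition $\Sigma$.
\end{lemma}

\begin{proof}
The translates are minimal nonempty tight sets. By Lemma \ref{Tight}(3), two distinct translates are disjoint or have union $\Sigma$. If $|Z|\leq g/2$, they are disjoint in either case. If $|Z|>g/2$, they cannot be disjoint, so their complements are. The Galois action is transitive, so in both cases the sets cover $\Sigma$.
\end{proof}

Let $m=\max_jm_j$, and let $I_\lambda=\{j\mid\lambda\in\Lambda_j\}$.

\begin{lemma}\label{Balanced}
Assume that $m\geq3$. For every cut $S$, there are a divisor $b\geq2$ of $g$ and a number $\varrho$ such that for all $\lambda\leq1/2$,
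$$b\ \text{divides}\ |I_\lambda|\qquad\text{and}\qquad|S\cap I_\lambda|=\varrho\,|I_\lambda|.$$
\end{lemma}

\begin{proof}
The smallest exponent is $1/(m+1)$, and $I=I_{1/(m+1)}$ indexes the zeros of order $m$. If $j\in I$, then $\Lambda_j$ also contains an exponent greater than $1/2$, namely $m/(m+1)$, or $(m-1)/(m+1)$ if $P_j$ is fixed, in which case $m\geq4$. Hence $|A_{1/(m+1)}|=|I|\leq(g-1)/2$.

Let $Z\subset A_{1/(m+1)}$ be a minimal nonempty tight set and let $b=|Z|$. Then $2\leq b\leq|I|$. By Lemma \ref{Blocks}, the translates of $Z$, which we call blocks, partition $\Sigma$. In particular $b$ divides $g$.

Let $\lambda\leq1/2$. The complement of $A_\lambda$ contains the identity and at least $|I|$ other embeddings, so it has more than $b$ elements. Thus $A_\lambda\cup Z'\neq\Sigma$ for every block $Z'$. It follows that $A_\lambda\cap Z'$ is tight, and so it is empty or equal to $Z'$. Therefore $A_\lambda$ is a union of blocks. By Lemma \ref{Tight}(2) and (3), $r'(A_\lambda)=\varrho|A_\lambda|$ with $\varrho=r'(Z)/b$. As $\lambda$ passes an exponent, $|A_\lambda|$ jumps by $|I_\lambda|$ and $r'(A_\lambda)$ jumps by $|S\cap I_\lambda|$. The lemma follows.
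\end{proof}

\begin{proof}[Proof of Theorem \ref{MainLoci}]
By contradiction, assume that $m\geq3$. Suppose that $I_\lambda$ and $I_{\lambda'}$ are nonempty and distinct for some $\lambda,\lambda'\leq1/2$. Then
$$a=\mathbf{1}_{I_\lambda}/|I_\lambda|-\mathbf{1}_{I_{\lambda'}}/|I_{\lambda'}|$$
is a nonzero vector of sum zero. By Lemma \ref{Balanced} it has sum zero on every cut, contradicting Lemma \ref{Separate}.

Hence the nonempty sets $I_\lambda$ with $\lambda\leq1/2$ all coincide. Since $j\in I_{1/(m_j+1)}$, they all equal $\{1,\ldots,s\}$. Taking $\lambda=1/(m+1)$ shows that all zeros have order $m$. Taking $\lambda=2/(m+1)$ shows that either all of them or none of them are fixed by $\iota$. Thus the $\Lambda_j$ are all equal, and $s$ divides $g-1$. Applying Lemma \ref{Balanced} to any cut gives an integer $b\geq2$ dividing both $s$ and $g$, which is impossible. This proves the first claim.

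For the second claim, assume that $\bigcup_j\Lambda_j$ has at least two elements, and fix a cut. The set $A_{1/(m+1)}$ is nonempty and tight, and has at most $g-2$ elements. It contains a minimal nonempty tight set $Z$, with $2\leq|Z|\leq g-2$. Lemma \ref{Blocks} gives a nontrivial Galois invariant partition of $\Sigma$, hence a field strictly between $\Q$ and $K$. If there is no such field, then every $\Lambda_j$ is $\{1/2\}$ or every $\Lambda_j$ is $\{1/3\}$. These are the two cases in the statement.
\end{proof}

\section{Pairs of Punctures at Roots of Unity}

For the rest of the paper, $g\geq3$ and $(X,\omega)\in\Hyp$ has zeros $P$ and $Q=\iota P$. The purpose of this section is to determine the fiber over an irreducible cusp.

\subsection{The Irreducible Cusp}

\begin{lemma}\label{Cusp}
There is a cusp whose fiber $X_0$ is a sphere with coordinate $z$, such that $P=0$, $Q=\infty$, $\iota(z)=1/z$, and the nodes are $g$ pairs $(z_j,z_j^{-1})$ of roots of unity. Over a disc $\Delta$ about this cusp, there is a meromorphic function $\Phi$ on $\mathcal{X}$ with divisor $N(P-Q)$ that restricts to $z^N$ on $X_0$.
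\end{lemma}

\begin{proof}
A shortest path from $P$ to $Q$ is a saddle connection. The fiber over the corresponding cusp has one part, which is rational and has $g$ nodes by Lemma \ref{Orth}. Choose $z$ so that $P$, $Q$ and $\iota$ are as stated. The stable form with poles only at the $j$-th node is negated by $\iota$, so $\iota$ exchanges the two punctures of that node.

By Theorem \ref{Torsion}, the torsion-free sheaf $f_*\mathcal{O}(N(Q-P))$ has rank one. Let $\Phi$ generate it near the cusp. Since $X_0$ is reduced and irreducible, $\Phi$ does not vanish identically on $X_0$, or else $\Phi/q$ would be a section. It has a zero of order at least $N$ at $P$, and its only pole is at $Q$, of order at most $N$. So it has divisor $N(P-Q)$ on every fiber near the cusp, and it is a multiple of $z^N$ on $X_0$. As $\Phi$ is well-defined at the nodes, $z_j^{2N}=1$.
\end{proof}

Define vectors and a bilinear form on $\C^g$ by
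$$v_k=(z_j^k-z_j^{-k})_{j=1}^g,\qquad (v,v')=\sum_jw_jv_{(j)}v'_{(j)},\qquad w_j=1/\mu_j>0,$$
where $v_{(j)}$ denotes the $j$-th entry of $v$. Call an integer $a$ a \emph{unit} if it is odd and prime to the orders of all the $z_j$. For each unit $a$ there is a Galois automorphism that sends $v_k$ to $v_{ak}$ for all $k$, and every Galois automorphism acts in this way. Let $[v]$ denote the line through $v$.

\begin{lemma}\label{TwoConditions}
\begin{itemize}
\item[(1)] As $a$ ranges over the units, $[v_a]$ ranges over exactly $g$ lines, and these are pairwise orthogonal.
\item[(2)] There is a unit $d$ such that $v_2=\alpha v_1+\beta v_d$, with $[v_d]\neq[v_1]$ and $\beta\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h^\sigma=(\mu_j\sigma(c_j))_j$. By Lemma \ref{Orth}, the $h^\sigma$ form an orthogonal basis for $(\cdot,\cdot)$, and $L_\sigma$ is spanned at the cusp by
$$\sum_j\sigma(c_j)\Big(\frac{1}{z-z_j}-\frac{1}{z-z_j^{-1}}\Big)dz=\sum_{k\geq1}(h^\sigma,v_k)\,z^{k-1}dz.$$
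Here the curves $\alpha_j$ are oriented around the punctures $z_j$. The exponents of $P$ are $1/g,\ldots,(g-1)/g$, each occurring once. By Lemma \ref{Filt}, we can order the embeddings so that the eigenform of $\sigma_k$ vanishes to order exactly $k-1$ at $P$. Therefore $[v_1]=[h^{\sigma_1}]$, and $v_2$ lies in the span of $h^{\sigma_1}$ and $h^{\sigma_2}$.

The Galois orbit of $[h^{\sigma_1}]$ is the set of all $[h^\sigma]$, and that of $[v_1]$ is the set of all $[v_a]$. This proves (1), and gives a unit $d$ with $[v_d]=[h^{\sigma_2}]$. Finally, $\beta\neq0$ because the ratios $z_j+z_j^{-1}$ of the entries of $v_2$ and $v_1$ are distinct.
\end{proof}

\subsection{Solving for the Punctures}

\begin{proposition}\label{Roots}
The number $p=2g+1$ is prime. After possibly replacing $z$ by $-z$, the numbers $z_j^{\pm1}$ are the nontrivial $p$-th roots of unity.
\end{proposition}

The proof uses only Lemma \ref{TwoConditions} and the fact that the $2g$ numbers $z_j^{\pm1}$ are distinct. We are free to replace any $z_j$ by its inverse. The $g$ lines $[v_a]$ are linearly independent, since they are orthogonal and the $v_a$ are purely imaginary.

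Let $M$ be the least positive integer such that $z_1^{2M}=\cdots=z_g^{2M}=\kappa$ for some $\kappa=\pm1$. Every integer with this property is a multiple of $M$, and the units are the integers prime to $2M$.

\begin{lemma}\label{Stabilizer}
For units $a$ and $b$, we have $[v_a]=[v_b]$ if and only if $a\equiv\pm b\pmod{2M}$. In particular, $2g=\varphi(2M)$.
\end{lemma}

\begin{proof}
The congruence clearly implies $v_a=\pm v_b$. For the converse, we may apply a Galois automorphism and assume that $b=1$. Let $v_a=\gamma v_1$. Then also $[v_{ad}]=[v_d]$. Conjugating Lemma \ref{TwoConditions}(2) shows that $v_{2a}$ lies in the span of $v_1$ and $v_d$, which is the span of $v_1$ and $v_2$. Dividing entrywise by $v_a$ gives constants $A,A'$ such that
$$z_j^a+z_j^{-a}=Ax_j+A',\qquad\text{where }x_j=z_j+z_j^{-1}.$$
Squaring the entries of $v_a=\gamma v_1$ gives $(Ax_j+A')^2-4=\gamma^2(x_j^2-4)$. There are at least three distinct $x_j$, so this is an identity of polynomials. Hence $A'=0$ and $A^2=\gamma^2=1$. It follows that $z_j^a=Az_j^{\epsilon}$ for all $j$, where $\epsilon=A\gamma$. Thus $M$ divides $(a-\epsilon)/2$.
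\end{proof}

For a complex number $\xi$, let $\nu(\xi)$ be the sum of the weights $w_j$ over all $j$ and all signs such that $z_j^{\pm2}=\xi$. The support of $\nu$ consists of at most $2g$ solutions of $\xi^M=\kappa$. Let $D(k)=\sum_\xi\nu(\xi)\xi^k$. Then $D$ is real and even, $D(k+M)=\kappa D(k)$, and
\begin{equation}\label{Inversion}
M\nu(\xi)=\sum_{k\bmod M}D(k)\xi^{-k}\qquad\text{if }\xi^M=\kappa.
\end{equation}
Say that integers $k$ and $l$ are \emph{linked} if neither is divisible by $M$ and $k^2-l^2$ is prime to $2M$. In that case $k+l$ and $k-l$ are units, and they define different lines by Lemma \ref{Stabilizer}. Since $(v_{k+l},v_{k-l})=D(k)-D(l)$, we get
\begin{equation}\label{Linked}
D(k)=D(l)\qquad\text{if $k$ and $l$ are linked.}
\end{equation}

\begin{lemma}\label{ModOdd}
The integer $M$ is odd.
\end{lemma}

\begin{proof}
By contradiction, assume that $M$ is even. Then $g=\varphi(M)$, so $M>2$. Hence $b=M+1$ is a unit with $b\not\equiv\pm1\pmod{2M}$, and $v_{2b}=\kappa v_2$. Conjugating Lemma \ref{TwoConditions}(2) shows that $v_2$ lies in the span of $v_b$ and $v_{bd}$. Since $v_2$ has a nonzero component along $[v_d]$, and $[v_d]\neq[v_{bd}]$, we must have $[v_d]=[v_b]$. So we may take $d=b$.

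If $\kappa=1$, then each entry of $v_b$ agrees up to sign with that of $v_1$. Thus $z_j+z_j^{-1}=\alpha\pm\beta$ takes at most two values, contradicting $g\geq3$.

If $\kappa=-1$, invert some of the $z_j$ so that $z_j^M=i$ for all $j$. The entries of $v_b$ are then $i(z_j+z_j^{-1})$, and every $z_j$ is a root of
$$z^4-(\alpha+i\beta)z^3+(\alpha-i\beta)z-1.$$
Hence $3\leq\varphi(M)=g\leq4$. It follows that $g=4$, that $\prod z_j=-1$, and that $M\in\{8,10,12\}$.

For these $M$, every $k$ not divisible by $M$ is linked to some $l$. Indeed, take $l$ of the opposite parity to $k$, with $l\not\equiv0\pmod4$ if $M=8$, with $l\not\equiv0,\pm k\pmod5$ if $M=10$, and with $l\not\equiv0\pmod4$ and $l\not\equiv\pm k\pmod3$ if $M=12$. Then $k+M$ is also linked to $l$, so $D(k)=D(k+M)=-D(k)$ and $D(k)=0$. By (\ref{Inversion}), $\nu$ is positive on all $M$ solutions of $\xi^M=-1$. Thus $M=8$ and the eight numbers $z_j^{\pm2}$ are distinct. The $z_j^2$ are then the four roots of $\xi^4=i$, whose product is $-i$. This contradicts $\prod z_j=-1$.
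\end{proof}

\begin{lemma}\label{ModPrime}
The integer $M$ is prime and $\kappa=1$. Each nontrivial $M$-th root of unity occurs exactly once among the $z_j^{\pm2}$.
\end{lemma}

\begin{proof}
Since $M$ is odd and $\varphi(M)=2g\geq6$, either $M=15$, or $M$ has a prime factor $p$ such that $p\geq7$ or $p^2\mid M$. If $M=15$, let $p=5$. Let $t=2M/p$. We claim that
$$D(k+t)=D(k)\qquad\text{if neither $k$ nor $k+t$ is divisible by $M$.}$$
We look for an integer $l$ linked to both. By the Chinese remainder theorem, we can require that $l$ have the opposite parity to $k$, and that $l\not\equiv\pm k$ modulo each prime factor of $M$ other than $p$. These conditions are the same for $k+t$. It remains to arrange that $l\not\equiv\pm k,\pm(k+t)\pmod p$ and $M\nmid l$.
\begin{itemize}
\item If $p\geq7$, a nonzero residue modulo $p$ is available.
\item If $p^2\mid M$, then $p\mid t$. So some residue modulo $p$ is available, and it has a nonzero lift modulo $p^2$.
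\item If $M=15$ and $3\mid k$, some residue modulo $5$ is available. Any such residue will do, because $3\nmid l$.
\item If $M=15$ and $3\nmid k$, we use two steps. Choose $k'\equiv k\pmod6$ divisible by $5$. Then $k$ and $k'$ are linked to a common integer prime to $5$, and so are $k+t$ and $k'$.
\end{itemize}
The claim now follows from (\ref{Linked}).

Let $C=D(0)-D(t)=\sum_\xi\nu(\xi)(1-\Re\xi^t)$. Since $M\nmid t$, not all $z_j^{2t}$ equal $1$, so $C>0$. By (\ref{Inversion}) and the claim,
$$M\nu(\xi)(\xi^t-1)=\sum_{k\bmod M}\big(D(k+t)-D(k)\big)\xi^{-k}=C(\xi^t-1),$$
because only $k=0$ and $k=-t$ contribute. Therefore $\nu(\xi)=C/M$ for each of the $M-M/p$ solutions of $\xi^M=\kappa$ with $\xi^t\neq1$. The support of $\nu$ has at most $2g=\varphi(M)\leq M-M/p$ elements, so equality holds. Thus $M=p^e$, and the $z_j^{\pm2}$ run exactly once through the numbers $\kappa\eta$, where $\eta$ is a primitive $M$-th root of unity. Moreover,
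$$D(k)=\frac CM\,\kappa^k\sum_\eta\eta^k.$$

If $e\geq2$, then $k=p^{e-1}$ is linked to $k+1$, while $D(k)\neq0=D(k+1)$. Hence $M=p=2g+1\geq7$. Then $1$ is linked to $2$, while $D(1)=-\kappa C/p$ and $D(2)=-C/p$. Hence $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Roots}]
By Lemma \ref{ModPrime}, $p=M=2g+1\geq7$ is prime and $z_j=\epsilon_j\eta_j$, where $\epsilon_j=\pm1$ and the $\eta_j^{\pm1}$ are the nontrivial $p$-th roots of unity. We must show that $\epsilon_j$ does not depend on $j$. Since $d$ is odd, Lemma \ref{TwoConditions}(2) reads
\begin{equation}\label{Signs}
\epsilon_j(\eta_j^2-\eta_j^{-2})=\alpha(\eta_j-\eta_j^{-1})+\beta(\eta_j^d-\eta_j^{-d}),
\end{equation}
with $\beta\neq0$ and $d\not\equiv0,\pm1\pmod p$. The square of this equation holds at every $p$-th root of unity. Let $\chi_k$ be the function $\eta^k+\eta^{-k}$ on these roots. The functions $\chi_0,\ldots,\chi_g$ are linearly independent, and comparing the nonconstant terms gives
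$$\chi_4=\alpha^2\chi_2+\beta^2\chi_{2d}+2\alpha\beta(\chi_{d+1}-\chi_{d-1}).$$

Suppose that $\alpha\neq0$. Since $\chi_2$ differs from $\chi_4$ and $\chi_{2d}$, it must be one of $\chi_{d\pm1}$, and so $d\equiv\pm3\pmod p$. Then $\chi_{2d}=\chi_6$ must be $\chi_2$ or $\chi_4$, which is impossible for $p\geq7$. Therefore $\alpha=0$ and $d\equiv\pm2\pmod p$. Now (\ref{Signs}) shows that $\epsilon_j$ is constant.
\end{proof}

\section{The Teichm\"uller Curve in $\Hyp$}

The goal of this section is to prove Theorem \ref{MainComp}. Proposition \ref{Roots} determines $X_0$, but it does not determine the twists with which its nodes are opened. We recover the whole family from the torsion condition and the periods over the $\alpha_j$. Let $T_p$ be the Chebyshev polynomial, defined by $T_p(\cos\theta)=\cos p\theta$. Let $\mathcal{V}$ be the space of odd polynomials of degree at most $p$, which has dimension $g+1$. We take $z_j=e^{2\pi ij/p}$, and we shrink $\Delta$ whenever necessary.

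\begin{lemma}\label{Equation}
There is a holomorphic map $q\mapsto S_q$ from $\Delta$ to $\mathcal{V}$, with $S_0=T_p$, such that for $q\neq0$ the fiber $X_q$ is the curve
$$y^2=4u^2\big(S_q(u)^2-1\big),\qquad\text{where }x=2u^2-1,$$
and $L$ is spanned by $dx/y=2\,du/\sqrt{S_q^2-1}$. The right side of the equation is regarded as a polynomial in $x$. The curve $\alpha_j$ is a lift of a small loop around $u=\cos(j\pi/p)$.
\end{lemma}

\begin{proof}
By Lemma \ref{Cusp}, $z_j^{2N}=1$, so $p\mid N$. The family over $\Delta$ minus the sections $P$ and $Q$ deformation retracts onto $X_0\setminus\{P,Q\}$. There $\Phi$ is the $(N/p)$-th power of the well-defined function $z^p$. Hence $\Phi=\psi^{N/p}$ for a meromorphic function $\psi$ with divisor $p(P-Q)$ that restricts to $z^p$. The product $\psi\cdot\iota^*\psi$ is a nonvanishing function of $q$ alone, and we rescale $\psi$ to make it equal to $1$.

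Let $x$ be the ratio of local generators of $L_{\sigma_{g-1}}$ and $L$. It is $\iota$-invariant and its only poles are simple poles along $P$ and $Q$. After an affine change, it restricts to $(z+z^{-1})/2$ on $X_0$. The invariant function $(\psi+\psi^{-1})/2$ is a polynomial $A_q(x)$ of degree $p$, with coefficients holomorphic in $q$, and $A_0=T_p$.

The polynomial $T_p+1$ has a simple root at $-1$ and double roots at $\cos((2j-1)\pi/p)$, for $1\leq j\leq g$. The double roots are neither branch values of $x$ on $X_0$ nor images of nodes, so $x$ is unramified over a neighborhood of them for small $q$. Since $A_q+1=(\psi+1)^2/(2\psi)$ vanishes to even order on $X_q$, the double roots persist. After translating $x$ by a holomorphic function of $q$ vanishing at $0$, we have $A_q+1=(x+1)R_q(x)^2$, with $R_q$ holomorphic in $q$.

The function $(\psi-\psi^{-1})/2$ is anti-invariant and has square $A_q^2-1$. Hence $X_q$ is the curve $y^2=(x+1)(A_q(x)-1)$. The form $dx/y$ has its zeros at the two points over $x=\infty$, so it spans $L$. Put $x=2u^2-1$ and $S_q(u)=uR_q(2u^2-1)$. Then $A_q+1=2S_q^2$, which gives the stated equation. Since $T_p(2u^2-1)+1=2T_p(u)^2$, we may choose the sign so that $S_0=T_p$. Finally, the $j$-th node lies over $x=\cos(2\pi j/p)$, which corresponds to $u=\cos(j\pi/p)$.
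\end{proof}

Let $\theta_j=j\pi/p$ for $1\leq j\leq g$, and fix a small $\varepsilon>0$. For $S\in\mathcal{V}$ near $T_p$, define
$$\Theta_j(S)=\oint_{|\theta-\theta_j|=\varepsilon}\frac{\sin\theta\,d\theta}{\sqrt{1-S(\cos\theta)^2}},$$
using the branch of the square root that equals $\sin p\theta$ when $S=T_p$. Let $\Theta=(\Theta_1,\ldots,\Theta_g)$. Then $\Theta_j(T_p)=2\pi i(-1)^j\sin(\theta_j)/p\neq0$.

\begin{lemma}\label{Submersion}
If $S\in\mathcal{V}$ is sufficiently close to $T_p$ and $\Theta(S)$ is proportional to $\Theta(T_p)$, then $S(u)=\gamma T_p(\rho u)$ for some $\gamma$ and $\rho$ near $1$.
\end{lemma}

\begin{proof}
We first show that $\Theta$ is a submersion at $T_p$. Given $\dot S\in\mathcal{V}$, let $G(\theta)=\sin\theta\,\dot S(\cos\theta)$. Differentiating and then integrating by parts gives
$$d\Theta_j(\dot S)=\oint\frac{G(\theta)\cos p\theta}{\sin^3p\theta}\,d\theta=\frac1{2p}\oint\frac{G'(\theta)}{\sin^2p\theta}\,d\theta=\frac{\pi i}{p^3}\,G''(\theta_j).$$
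As $\dot S$ varies, both $G$ and $G''$ range over the span of $\sin2k\theta$, for $1\leq k\leq g+1$. The matrix $(\sin(2\pi jk/p))_{1\leq j,k\leq g}$ is invertible, so $d\Theta$ is onto. Therefore the preimage of the line through $\Theta(T_p)$ is a smooth complex surface near $T_p$.

The polynomials $\gamma T_p(\rho u)$ also form a smooth surface near $T_p$, because $T_p$ and $uT_p'$ are independent. It suffices to show that this surface lies in the first one. The substitution $u\mapsto\rho u$ multiplies $\Theta$ by $\rho^{-1}$, so let $S=\gamma T_p$. With $\theta=\theta_j+\tau$, the square root equals $(-1)^jr(\tau)$, where
$$r(\tau)=\sin p\tau\,\sqrt{1+(1-\gamma^2)\cot^2p\tau}$$
is an odd function on $|\tau|=\varepsilon$ that does not depend on $j$. Expand $\sin\theta=\sin\theta_j\cos\tau+\cos\theta_j\sin\tau$. The second term contributes the integral of an even function over the circle, which is zero. Hence
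$$\Theta_j(\gamma T_p)=(-1)^j\sin\theta_j\oint\frac{\cos\tau}{r(\tau)}\,d\tau,$$
and $\Theta(\gamma T_p)$ is proportional to $\Theta(T_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainComp}]
Let $(X,\omega)\in\Hyp$ generate an algebraically primitive Teichm\"uller curve. By Proposition \ref{Roots}, $p=2g+1$ is prime.

For $q\neq0$, the vector $\Theta(S_q)$ gives the periods over the $\alpha_j$ of a generator of $L$, up to a common factor and signs that do not depend on $q$. These periods are proportional to $c$, so the line through $\Theta(S_q)$ is constant. By continuity, it is the line through $\Theta(T_p)$. Lemma \ref{Submersion} now gives $S_q(u)=\gamma(q)T_p(\rho(q)u)$. After rescaling $u$ and $y$, the fiber $X_q$ and its generating differential become
$$y^2=(x+1)\big(T_p(x)-t\big),\qquad\frac{dx}{y},$$
where $t=2\gamma(q)^{-2}-1$. The holomorphic function $t(q)$ equals $1$ at $q=0$, and it is not constant because $X_q$ is smooth for $q\neq0$. Thus the Teichm\"uller curve contains the surfaces above for all $t\neq1$ sufficiently close to $1$.

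Consequently, any two algebraically primitive Teichm\"uller curves in $\Hyp$ contain a common surface with the same differential up to scale, and so they coincide. When $2g+1$ is prime, the regular $(4g+2)$-gon generates such a curve \cite{Ve1,Ve2}, and the theorem follows.
\end{proof}

\end{document}
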